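\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]
\numberwithin{equation}{section}

\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\vep}{\varepsilon}
\newcommand{\vn}{\mathbin{\bar\otimes}}
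\newcommand{\cb}{\mathrm{cb}}

\begin{document}

\title[Noncommutative $L_p$-spaces and the Ramsey property]{Complete isometries, contractive projections and the Ramsey property for noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every subspace of a noncommutative $L_p$-space a canonical envelope, which is a corner of another noncommutative $L_p$-space. When $0<p<\infty$ is not an even integer, we prove that every complete isometry between subspaces extends to their envelopes. This is the noncommutative form of the theorem of Plotkin, Rudin and Hardin, for arbitrary subspaces and arbitrary von Neumann algebras. The same method gives the noncommutative form of And\^o's theorem: for $1<p<\infty$, $p\neq2$, a subspace is completely contractively complemented if and only if it equals its envelope.

For $p\ge1$ not an even integer, we deduce that the $L_p$-space of the hyperfinite $\mathrm{III}_1$ factor is an approximately ultrahomogeneous operator space with extremely amenable automorphism group, and that its finite-dimensional subspaces have the approximate Ramsey property. The finite-dimensional subspaces of all noncommutative $L_p$-spaces also form an amalgamation class, but property (T) prevents this class from having the Ramsey property.
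\end{abstract}

\maketitle

\section{Introduction}

A topological group is \emph{extremely amenable} if it fixes a point whenever it acts continuously on a nonempty compact space. For the automorphism group of a sufficiently homogeneous structure, the Kechris--Pestov--Todorcevic correspondence \cite{KPT,MT} translates this into a Ramsey property of the small substructures. Two questions thus arise for any natural family of spaces. Does it have a homogeneous member? And which of its finite-dimensional pieces obey a Ramsey theorem?

In Banach space theory the basic homogeneous objects are the Gurarij space and the Lebesgue spaces. The Ramsey property of the Gurarij space, and of the closely related Poulsen simplex, was proved in \cite{BLLM1}. Barto\v{s}ov\'a, L\'opez-Abad, Lupini and Mbombo \cite{BLLM2} then established it for the noncommutative analogues of these two objects, in the setting of operator spaces and systems. As for the Lebesgue spaces, Lusky \cite{Lus} showed that $L_p[0,1]$ is approximately ultrahomogeneous when $p$ is not an even integer, and Giordano and Pestov \cite{GP} showed that its isometry group is extremely amenable. The corresponding Fra\"{\i}ss\'e and Ramsey theory was developed in \cite{FLMT}.

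The isometric theory of $L_p$ rests on two rigidity theorems. The first, due to Plotkin, Rudin and Hardin \cite{Plo,Rud,Har}, says that if $p$ is not an even integer, then an isometry defined on a subspace of an $L_p$-space extends to a canonical $L_p$-space generated by that subspace. The second, due to Douglas and And\^o \cite{Dou,And}, says that for $p\ne2$ the ranges of contractive projections are exactly these generated $L_p$-spaces. We refer to \cite{FL} for their role in the study of homogeneous Banach spaces.

To our knowledge, only special cases of these theorems were available for the space $L_p(M)$ of a von Neumann algebra $M$. Isometries defined on the whole of $L_p(M)$ were described by Yeadon \cite{Yea} in the tracial case, and $2$-isometries by Junge, Ruan and Sherman \cite{JRS} in general. For subspaces, the closest result is due to de la Salle \cite{dlS}. He proved the extension theorem for a unital complete isometry when the algebras are finite and the subspace contains the unit and consists of bounded operators. Completely contractive projections were classified by Ng and Ozawa \cite{NO} for $p=1$. For Schatten classes they were classified by Le Merdy, Ricard and Roydor \cite{LRR}, building on work of Arazy and Friedman \cite{AF}. For general $M$ and $p>1$, the descriptions in \cite{AR,Arh} require the projection to be $2$-positive or contractively decomposable.

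In this paper we prove both theorems without such restrictions. To a subspace $E\subseteq L_p(M)$ we attach an \emph{envelope} $\Env(E)\subseteq L_p(M)$, which is completely isometric to a corner $e_1L_p(A)e_2$ of a noncommutative $L_p$-space. Our main result, Theorem \ref{thm:ext}, states that \emph{if $0<p<\infty$ is not an even integer, then every complete isometry $T:E\to L_p(N)$ extends to a complete isometry from $\Env(E)$ onto $\Env(TE)$, implemented by an isomorphism of von Neumann algebras}. There is no hypothesis on $E$, $M$ or $N$, and algebras of type III are allowed. Theorem \ref{thm:proj} states that \emph{if $1<p<\infty$ and $p\neq 2$, then $E$ is the range of a completely contractive projection if and only if $E=\Env(E)$}.

These results let us answer the two opening questions for $1\le p<\infty$ not an even integer. Let $R$ be the hyperfinite factor of type $\mathrm{III}_1$. We show that the operator space $L_p(R)$ is approximately ultrahomogeneous, so it is a noncommutative analogue of $L_p[0,1]$. Its automorphism group is extremely amenable, and its finite-dimensional subspaces, as well as those of the Schatten classes $S_p^n$, have the approximate Ramsey property. We do not claim the uniform version of homogeneity that is proved for $L_p[0,1]$ in \cite{FLMT}.

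Beyond the hyperfinite case a new phenomenon appears. The class of all finite-dimensional subspaces of noncommutative $L_p$-spaces has the amalgamation property, but it \emph{fails} the approximate Ramsey property. In the classes studied in \cite{BLLM1,BLLM2} the two properties hold together. Here they are separated by Kazhdan's property (T).

Both rigidity theorems come from one expansion. Recovering moments from a Taylor series of the norm is classical, and separating noncommutative moments by cyclic matrix coefficients is the idea of \cite{dlS}. The new points are where we expand and how we read the coefficients. Given $x_1,\dots,x_d\in E$, we expand around the square function $\sum x_i^*x_i$, with respect to which all the products $x_i^*x_j$ are bounded. We then compute the coefficients as traces of bounded operators in the continuous core of $M$. They carry a factor $\sin(\pi p/2)$, which accounts for the exceptional exponents.

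The paper is organized as follows. Section \ref{sec:basic} recalls Haagerup's $L_p$-spaces and the approximate Ramsey property, and introduces envelopes. In Section \ref{sec:rigid} we prove the theorems on complete isometries and on projections. Section \ref{sec:hyp} treats $L_p(R)$. Finally, in Section \ref{sec:T} we prove amalgamation for the full class and show that its Ramsey property fails.

\section{Noncommutative $L_p$-spaces and the Ramsey property}\label{sec:basic}

\subsection{Haagerup's $L_p$-spaces}

The facts in this subsection can be found in \cite{Ter,PX,FK}. Let $M$ be a von Neumann algebra. Its \emph{core} $\mc M$ is the crossed product of $M$ by a modular group. It carries a normal faithful semifinite trace $\tau$ and an action $\theta$ of $\R$ with $\tau\circ\theta_s=e^{-s}\tau$ and fixed point algebra $M$. We write $\mc L^0(\mc M)$ for the $*$-algebra of $\tau$-measurable operators, with the topology of convergence in measure, and $\mc L^t=\mc L^t(\mc M)$ for the tracial $L_t$-space of $(\mc M,\tau)$. We use repeatedly that $\tau(xy)=\tau(yx)$ whenever $x,y$ are measurable and $xy,yx\in\mc L^1$ \cite{BK}.

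For $0<p<\infty$, Haagerup's space is
\[
L_p(M)=\{x\in\mc L^0(\mc M):\theta_s(x)=e^{-s/p}x\text{ for all }s\in\R\}.
\]
If $x=u|x|$ is the polar decomposition of $x\in L_p(M)$, then $u\in M$. The (quasi-)norm of $x$ determines its distribution, and is determined by it:
\begin{equation}\label{eq:dist}
\tau(f(|x|))=\|x\|_p^p\int_0^\infty f(t)\,p\,t^{-p-1}\,dt
\end{equation}
for Borel $f\ge0$ with $f(0)=0$. Equivalently, the generalized singular numbers of $x$ are $\mu_t(x)=t^{-1/p}\|x\|_p$. The space $L_1(M)$ is the predual of $M$ through a functional $\tr$, which satisfies
\begin{equation}\label{eq:dual}
\tau(c^{1/2}\xi c^{1/2})=\tr\Big(\xi\int_\R\theta_s(c)\,ds\Big)
\end{equation}
for all $\xi\in L_1(M)$ and all $c\in\mc M_+$ for which the integral is bounded.

For $1<p<\infty$ the space $L_p(M)$ is uniformly convex and smooth. Its dual is $L_{p'}(M)$ under the pairing $\tr(\eta^*x)$, and $x=u|x|$ is normed by a multiple of $J(x)=u|x|^{p-1}$. For $p\ge1$ the \emph{Mazur map} $\mc S:L_p(M)\to L_2(M)$, $u|x|\mapsto u|x|^{p/2}$, and its inverse are uniformly continuous on the unit balls, with moduli independent of $M$ \cite{Ric}.

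The core of $M_k(M)$ is $M_k(\mc M)$, with the trace $\mathrm{Tr}\otimes\tau$, which we again call $\tau$. Thus $M_k(L_p(M))=L_p(M_k(M))$. Rectangular matrices are normed by adding zeros. A linear map $T$ from a subspace of $L_p(M)$ into $L_p(N)$ is a \emph{complete isometry} if every $\mathrm{id}_{M_k}\otimes T$ is isometric for these norms. Complete contractions and $\|T\|_\cb$ are defined in the same way. For $p\ge1$ these are the usual notions for the natural operator space structure of $L_p(M)$; see \cite{Pis,JRS}.

\subsection{Envelopes}

Subalgebras are not required to contain the unit. A trace-preserving $*$-isomorphism of semifinite algebras extends to their measurable operators, and we use the same name for the extension. We need the following standard lemma.

\begin{lemma}\label{lem:gns}
Let $(g_i)$ and $(g_i')$ be families of bounded integrable elements in two semifinite von Neumann algebras. Let $\mc A$ and $\mc A'$ be the weak*-closed $*$-algebras that they generate. Then the traces are semifinite on $\mc A$ and $\mc A'$. If $\tau(W(g))=\tau(W(g'))$ for every nonempty $*$-monomial $W$, then there is a trace-preserving $*$-isomorphism $\mc A\to\mc A'$ sending $g_i$ to $g_i'$.
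\end{lemma}

\begin{proof}
Let $\mc A_0$ be the span of the monomials $W(g)$. By Kaplansky's theorem, a net of contractions $e_\lambda\in\mc A_0$ converges $*$-strongly to the unit of $\mc A$. For $a\in\mc A$ the elements $ae_\lambda$ are integrable, so $\tau$ is semifinite on $\mc A$. The closure of $\mc A_0$ in $\mc L^2(\mc A)$ is a left $\mc A$-module. It therefore contains each $ae_\lambda$, and so it is all of $\mc L^2(\mc A)$. Hence $W(g)\mapsto W(g')$ extends to a unitary $\mc L^2(\mc A)\to\mc L^2(\mc A')$, and this unitary implements the isomorphism. The trace is preserved because $\tau(a)=\sup\{\tau(w^*aw):w\in\mc A_0,\ \|w\|\le1\}$ for $a\ge 0$.
\end{proof}

Call a weak*-closed $*$-subalgebra $\mc A\subseteq\mc M$ a \emph{subcore} if it is $\theta$-invariant and $\tau$ is semifinite on it. A semifinite algebra with a trace-scaling flow is the core of its fixed point algebra \cite[Chapter XII]{Tak}, \cite{FT}. So $\mc A$ is the core of $A=\mc A\cap M$, and
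\[
L_p(A)=L_p(M)\cap\mc L^0(\mc A),
\]
where $\mc L^0(\mc A)$ is the closure of $\mc A$ in measure. By \eqref{eq:dist} this inclusion is completely isometric, and for $p=1$ it preserves $\tr$. For $1\le p<\infty$, the (pre)adjoint of the inclusion $L_{p'}(A)\subseteq L_{p'}(M)$ is thus a completely contractive projection of $L_p(M)$ onto $L_p(A)$. Likewise, the adjoint of $L_1(A)\subseteq L_1(M)$ is a normal conditional expectation onto $A$, which is faithful on $1_AM1_A$. Conversely, a faithful normal conditional expectation onto a subalgebra identifies the core of that subalgebra with a subcore \cite{JX}.

For $x\in L_p(M)$ put $\tilde x=e_{12}\otimes x\in L_p(M_2(M))$. For $f\in C_c(0,\infty)$ put
\[
g_{x,f}=\tilde x\,f(\tilde x^*\tilde x)=e_{12}\otimes xf(x^*x).
\]
This is a bounded operator whose supports have finite trace.

\begin{definition}[Envelope]
Let $E\subseteq L_p(M)$ be a linear subspace. Let $\mc A_E$ be the weak*-closed $*$-subalgebra of $M_2(\mc M)$ generated by the $g_{x,f}$, for $x\in E$ and $f\in C_c(0,\infty)$. The \emph{envelope} of $E$ is
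\[
\Env(E)=\{z\in L_p(M):\tilde z\in\mc L^0(\mc A_E)\}.
\]
\end{definition}

We have
\begin{equation}\label{eq:theta}
\theta_s(g_{x,f})=e^{-s/p}g_{x,f_s},\qquad f_s(t)=f(e^{-2s/p}t).
\end{equation}
So $\mc A_E$ is a subcore. Let $A_E$ be its fixed point algebra. If $f_n$ increases to $1$ locally uniformly on $(0,\infty)$, then $g_{x,f_n}\to\tilde x$ in measure. Hence $\Env(E)$ is a closed subspace containing $E$. Let $e_1$ and $e_2$ be the suprema of the left and of the right supports of the $\tilde x$, for $x\in E$. They are orthogonal projections in $A_E$ whose sum is its unit. The next proposition follows at once from these remarks.

\begin{proposition}\label{prop:env}
Let $0<p<\infty$ and $E\subseteq L_p(M)$.
\begin{enumerate}[(1)]
\item The map $z\mapsto\tilde z$ is a complete isometry from $\Env(E)$ onto $e_1L_p(A_E)e_2$.
\item The envelope is monotone in $E$, and $\mc A_{\Env(E)}=\mc A_E$. In particular $\Env(\Env(E))=\Env(E)$.
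\item If $p\ge1$, then $\Env(E)$ is the range of a completely contractive projection on $L_p(M)$.
\end{enumerate}
\end{proposition}

\begin{example}\label{ex:trace}
Suppose that $M$ has a faithful normal tracial state $\tau_M$. Then $\mc M=M\vn L_\infty(\R)$, and $x\in L_p(M,\tau_M)$ is identified with $xh$ for a fixed nonsingular positive generator $h$ of $L_\infty(\R)$. Suppose that $1\in E$. Let $M_E$ be the von Neumann algebra generated by the polar parts and the spectral projections of the elements of $E$. Since $e_{12}\otimes h\in\mc L^0(\mc A_E)$, the algebra $\mc A_E$ contains $M_2(L_\infty(\R))$. Dividing by $h$ on its spectral subspaces gives $\mc A_E=M_2(M_E\vn L_\infty(\R))$. Hence $\Env(E)=L_p(M_E,\tau_M)$.
\end{example}

\subsection{The approximate Ramsey property}

Let $p\ge1$. For operator spaces $X$ and $Y$, let $\Emb(X,Y)$ be the set of complete isometries $X\to Y$, with the distance $\|\phi-\psi\|_\cb$. It is compact if $X$ and $Y$ are finite-dimensional. Let $\Aut(Y)$ be the group of surjective complete isometries of $Y$, with the topology of pointwise convergence. We use the terminology of \cite{BLLM2}.

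\begin{definition}
\mbox{}
\begin{enumerate}[(a)]
\item An operator space $V$ is \emph{approximately ultrahomogeneous} if, for every finite-dimensional $X\subseteq V$, the restrictions to $X$ of the elements of $\Aut(V)$ are dense in $\Emb(X,V)$.
\item Given a finite coloring of $\Emb(X,Z)$, a subset is \emph{$\vep$-monochromatic} if it lies in the $\vep$-neighborhood of one color class.
\item A class $\mc K$ of finite-dimensional operator spaces has the \emph{approximate Ramsey property (ARP)} if for all $X,Y\in\mc K$, $k\in\N$ and $\vep>0$ there is $Z\in\mc K$ such that every $k$-coloring of $\Emb(X,Z)$ admits $\gamma\in\Emb(Y,Z)$ for which $\gamma\circ\Emb(X,Y)$ is $\vep$-monochromatic.
\end{enumerate}
\end{definition}

By \cite[\S2.3]{BLLM2}, one obtains the same property if finite colorings are replaced by Lipschitz ones.

\section{Complete isometries and completely contractive projections}\label{sec:rigid}

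Throughout this section $q=p/2$, and
\[
\kappa(t)=\frac{t}{1+t},\qquad b(t)=\frac{t^{1/2}}{1+t}.
\]

\subsection{A Taylor expansion of the norm}

For $a\in L_q(M)_+$, a self-adjoint $y\in M$ and a small real $\vep$, put
\[
a_\vep=a^{1/2}(1+\vep y)a^{1/2}\in L_q(M)_+ .
\]
For $s>0$ let $\kappa_s=a(s+a)^{-1}$ and $b_s=a^{1/2}(s+a)^{-1}$. These operators are bounded. In $\mc L^0(\mc M)$ we have
\[
s+a_\vep=(s+a)^{1/2}\big(1+\vep\kappa_s^{1/2}y\kappa_s^{1/2}\big)(s+a)^{1/2}.
\]
Inverting, we obtain the norm convergent series
\begin{equation}\label{eq:res}
(s+a_\vep)^{-1}=(s+a)^{-1}+\sum_{n\ge1}\vep^nC_n(s),\qquad C_n(s)=(-1)^n\,b_s\,y\,(\kappa_sy)^{n-1}\,b_s ,
\end{equation}
whose sum is jointly analytic in $\vep$ and $s$.

\begin{lemma}\label{lem:taylor}
Let $q>0$. The function $\vep\mapsto\|a_\vep\|_q^q$ is real analytic near $0$. For every integer $n>q$, its $n$-th Taylor coefficient is
\[
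\frac{(-1)^{n+1}}{n}\cdot\frac{\sin\pi q}{\pi}\cdot\tau\big((\kappa(a)y)^n\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dist}, for each integer $m>q$ we have $\kappa_s\in\mc L^m$ and $b_s\in\mc L^{2m}$. Both depend smoothly on $s$ in these norms. Fix such an $m$. Again by \eqref{eq:dist},
\begin{equation}\label{eq:beta}
\tau(\kappa(a_\vep)^m)=\frac{q\,\Gamma(m-q)\Gamma(q)}{\Gamma(m)}\,\|a_\vep\|_q^q .
\end{equation}
Since $\|C_n(1)\|_{\mc L^m}\le\|b_1\|_{\mc L^{2m}}^2\|y\|^n$, the series $\kappa(a_\vep)=\kappa(a)-\sum_{n\ge1}\vep^nC_n(1)$ converges in $\mc L^m$. So $\kappa(a_\vep)^m$ is an analytic function of $\vep$ with values in $\mc L^1$. This proves the first assertion.

Let $K_n$ be the $n$-th Taylor coefficient of $\kappa(a_\vep)^m=(1-(1+a_\vep)^{-1})^m$. We expand by the binomial theorem and use
\[
(s+a_\vep)^{-j}=\frac{(-1)^{j-1}}{(j-1)!}\,\partial_s^{j-1}(s+a_\vep)^{-1}.
\]
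For $n\ge1$ this gives
\begin{equation}\label{eq:Kn}
K_n=-\sum_{j=1}^m\binom mj\frac{C_n^{(j-1)}(1)}{(j-1)!}.
\end{equation}

Now let $n>q$. By H\"older's inequality, $s\mapsto C_n(s)$ is smooth with values in $\mc L^1$. Put $F(s)=\tau((\kappa_sy)^n)$. We have $\theta_t(\kappa_s)=\kappa_{e^{t/q}s}$, $\theta_t(y)=y$ and $\tau\circ\theta_t=e^{-t}\tau$. Therefore $F(s)=s^{-q}F(1)$. Since $\partial_s\kappa_s=-b_s^2$, we get
\[
\tau(C_n(s))=\frac{(-1)^{n+1}}{n}F'(s)=\frac{(-1)^nq}{n}\,F(1)\,s^{-q-1}.
\]
We insert this in \eqref{eq:Kn} and apply Vandermonde's identity:
\[
\tau(K_n)=\frac{(-1)^{n+1}q}{n}F(1)\sum_{j=1}^m\binom mj\binom{-q-1}{j-1}
=\frac{(-1)^{n+1}q}{n}F(1)\binom{m-q-1}{m-1}.
\]
The last binomial coefficient equals $\Gamma(m-q)/(\Gamma(m)\Gamma(1-q))$. The lemma follows from \eqref{eq:beta} and the reflection formula for $\Gamma$.
\end{proof}

We next realize $\|a_\vep\|_q^q$ as the $p$-th power of the norm of a matrix over a given subspace. Let $x=(x_1,\dots,x_d)$ be a tuple in $L_p(M)$. Put $H=\sum_ix_i^*x_i\in L_q(M)_+$, and let $r$ be its support. The polar decomposition of the column with entries $x_i$ gives
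\begin{equation}\label{eq:polar}
x_i=v_iH^{1/2},\qquad v_i\in Mr,\qquad \sum_iv_i^*v_i=r .
\end{equation}
Let $\mc B_x\subseteq\mc M$ be the weak*-closed $*$-algebra generated by the elements $f(H)v_i^*v_jf'(H)$, for $f,f'\in C_c(0,\infty)$. It has unit $r$ and contains the $v_i^*v_j$. Moreover $H$ and the $x_i^*x_j$ belong to $\mc L^0(\mc B_x)$.

Let $D\in M_k$ be diagonal with positive entries, and let $c=(c_{ij})\in M_d(M_k)$. Put
\begin{equation}\label{eq:ay}
a=D\otimes H,\qquad y=y(c)=\sum_{i,j}c_{ij}\otimes v_i^*v_j .
\end{equation}
Suppose that $c$ is self-adjoint. For small $\vep$, the block matrix $\big(D^{1/2}(\delta_{ij}1+\vep c_{ij})D^{1/2}\big)_{i,j}$ is positive and invertible. Write its positive square root as $(\alpha_1|\cdots|\alpha_d)$, where each $\alpha_i$ has size $dk\times k$. By \eqref{eq:polar},
\begin{equation}\label{eq:X}
X_\vep=\sum_i\alpha_i\otimes x_i\qquad\text{satisfies}\qquad X_\vep^*X_\vep=a_\vep .
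\end{equation}
In particular $\|X_\vep\|_p^p=\|a_\vep\|_q^q$. The scalar matrices $\alpha_i$ do not depend on the tuple $x$.

\subsection{Extension of complete isometries}

\begin{proposition}\label{prop:right}
Suppose that $0<p<\infty$ is not an even integer. Let $x$ and $x'$ be $d$-tuples in $L_p(M)$ and $L_p(N)$ such that $x_i\mapsto x_i'$ defines a complete isometry. Then there is a trace-preserving $*$-isomorphism $\pi:\mc B_x\to\mc B_{x'}$ with $\pi(x_i^*x_j)=x_i'^*x_j'$ for all $i,j$.
\end{proposition}

\begin{proof}
Objects built from $x'$ carry a prime. Fix an integer $n>\max\{q,1\}$, take $k=n$, and let $D=\mathrm{diag}(t_1,\dots,t_n)$. If $c$ is self-adjoint, then \eqref{eq:X} gives $\|a_\vep\|_q=\|a_\vep'\|_q$ for all small $\vep$. Since $\sin\pi q\ne0$, Lemma \ref{lem:taylor} yields
\[
\tau\big((\kappa(a)y(c))^n\big)=\tau\big((\kappa(a')y'(c))^n\big).
\]
Both sides are complex polynomials in the entries of $c$, so the equality holds for every $c$.

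Let $y_1,\dots,y_n$ be elements of the form $v_i^*v_j$. Choose $c$ with $y(c)=\sum_le_{l,l+1}\otimes y_l$, where the indices are taken modulo $n$. After dividing by $n$ we obtain
\begin{equation}\label{eq:mom}
\tau\big(f_1(H)y_1\cdots f_n(H)y_n\big)=\tau\big(f_1(H')y_1'\cdots f_n(H')y_n'\big)
\end{equation}
for the functions $f_l(t)=\kappa(t_lt)$.

Let $d\nu=t^{-q-1}dt$. The dilates of $\kappa$ span a dense subspace of $L_n(\nu)$. Indeed, suppose that $g\in L_{n'}(\nu)$ and that $\int t(s+t)^{-1}g\,d\nu=0$ for all $s>0$. Differentiating at $s=1$, we see that the finite measure $\kappa g\,d\nu$ annihilates all polynomials in $(1+t)^{-1}$. Hence $g=0$.

By \eqref{eq:dist} and H\"older's inequality, both sides of \eqref{eq:mom} are bounded multilinear forms on $L_n(\nu)$. So \eqref{eq:mom} holds for all $f_l\in C_c(0,\infty)$. It then holds for every $n\ge1$ as well. Indeed, a word can be lengthened by writing $f(H)=\sum_if(H)v_i^*v_ig(H)$, where $g\in C_c(0,\infty)$ equals $1$ on the support of $f$.

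Lemma \ref{lem:gns} now gives a trace-preserving isomorphism $\pi$ that matches the generators of $\mc B_x$ and $\mc B_{x'}$. It satisfies $\pi(H)=H'$ and $\pi(v_i^*v_j)=v_i'^*v_j'$. The conclusion follows from \eqref{eq:polar}.
\end{proof}

\begin{theorem}[Extension theorem]\label{thm:ext}
Suppose that $0<p<\infty$ is not an even integer. Let $M$ and $N$ be von Neumann algebras, let $E\subseteq L_p(M)$ be a linear subspace, and let $T:E\to L_p(N)$ be a complete isometry.
\begin{enumerate}[(1)]
\item There is a unique normal $*$-isomorphism $\Pi:\mc A_E\to\mc A_{TE}$ that preserves $\tau$ and satisfies $\Pi(\tilde x)=\widetilde{Tx}$ for all $x\in E$. It commutes with $\theta$.
\item The map $T$ has a unique extension to a complete isometry $\widehat T:\Env(E)\to L_p(N)$. Its range is $\Env(TE)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1): We compare the $*$-moments of the families $(g_{x,f})$ and $(g_{Tx,f})$. These elements lie in the $(1,2)$ corner. So a monomial has trace zero unless, up to a cyclic permutation, it is a product of terms
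\begin{equation}\label{eq:pair}
g_{x_i,f}^*\,g_{x_j,f'}=e_{22}\otimes\bar f(x_i^*x_i)\,x_i^*x_j\,f'(x_j^*x_j).
\end{equation}
Let $x$ be the finite tuple of elements of $E$ that occur in the monomial. The second factor in \eqref{eq:pair} lies in $\mc B_x$. The isomorphism of Proposition \ref{prop:right} sends it to the corresponding element for $Tx$. Hence the moments agree.

Lemma \ref{lem:gns} gives $\Pi$ with $\Pi(g_{x,f})=g_{Tx,f}$. Passing to the limit in measure, we get $\Pi(\tilde x)=\widetilde{Tx}$. Conversely, this last condition determines $\Pi$ on the generators, so $\Pi$ is unique. It commutes with $\theta$ by \eqref{eq:theta}.

(2): The map $\Pi$ sends $L_p(A_E)$ onto $L_p(A_{TE})$, and it sends the projections $e_1,e_2$ of $E$ to those of $TE$. It is completely isometric on $L_p(A_E)$, by \eqref{eq:dist}. Proposition \ref{prop:env}(1) then turns it into the desired map $\widehat T$.

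Suppose that $T'$ is any completely isometric extension of $T$ to $\Env(E)$. Applying (1) to $T'$ gives an isomorphism defined on $\mc A_{\Env(E)}=\mc A_E$. It agrees with $\Pi$ on the generators of $\mc A_E$, so $T'=\widehat T$.
\end{proof}

In the tracial case this removes the boundedness hypothesis from the theorem of \cite{dlS}.

\begin{corollary}\label{cor:trace}
Suppose that $0<p<\infty$ is not an even integer. Let $M$ and $N$ have faithful normal tracial states, let $1\in E\subseteq L_p(M,\tau_M)$, and let $T:E\to L_p(N,\tau_N)$ be a unital complete isometry. Then $T$ is induced by a trace-preserving $*$-isomorphism $M_E\to N_{TE}$.
\end{corollary}

\begin{proof}
In the notation of Example \ref{ex:trace}, $\Pi$ fixes $e_{12}\otimes h$. Hence it fixes the matrix units and $h$. Its restriction to the fixed points of $\theta$ in a diagonal corner is the required isomorphism.
\end{proof}

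\begin{remark}
The restriction on $p$ is necessary, as in the commutative case \cite{Rud}. Let $p$ be even. Take two bounded real random variables $x$ and $x'$ with the same first $p$ moments, where $x$ is finitely valued and $x'$ is not. For scalar matrices $\alpha,\beta$, the function $t\mapsto\mathrm{Tr}|\alpha+t\beta|^p$ is a polynomial of degree at most $p$. So $1\mapsto1$, $x\mapsto x'$ is a complete isometry. Yet only one of the two envelopes is finite-dimensional.
\end{remark}

\subsection{Completely contractive projections}

We now use the expansion \eqref{eq:res} to study the first variation of the norm.

\begin{lemma}\label{lem:orth}
Let $1<p<2$ and $X,Z\in L_p(M)$.
\begin{enumerate}[(1)]
\item For every $w\in\mc M$, the operators $b(X^*X)wZ$ and $Zb(X^*X)$ belong to $\mc L^1$.
\item If $\|X+tZ\|_p\ge\|X\|_p$ for all $t\in\C$, then $\tau\big((1+X^*X)^{-1}X^*Z\big)=0$.
\end{enumerate}
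\end{lemma}

\begin{proof}
(1): We have $\mu_t(b(X^*X))\le\min\{1,\mu_t(X)\}$, and $\mu_{2t}(AB)\le\mu_t(A)\mu_t(B)$ for measurable $A,B$. So the singular numbers of both operators are at most a constant times $t^{-1/p}\min\{1,t^{-1/p}\}$. This function is integrable because $1<p<2$.

(2): Let $X=u|X|$ and $\xi=|X|^{p-1}u^*Z\in L_1(M)$. By smoothness, the hypothesis gives $\tr(\xi)=0$. Put $c=|X|^{2-p}(1+|X|^2)^{-1}$. This operator is bounded, and $\int\theta_s(c)\,ds$ is a finite scalar multiple of the support of $|X|$. By \eqref{eq:dual}, $\tau(c^{1/2}\xi c^{1/2})=0$. On the other hand, $c\xi=(1+X^*X)^{-1}X^*Z=b(X^*X)u^*Z$ is integrable by (1). Hence $\tau(c\xi)=0$.
\end{proof}

\begin{theorem}[Projection theorem]\label{thm:proj}
Let $1<p<\infty$, $p\neq2$, and let $M$ be a von Neumann algebra. The following are equivalent for a subspace $E\subseteq L_p(M)$:
\begin{enumerate}[(1)]
\item $E$ is the range of a completely contractive projection on $L_p(M)$.
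\item $E=\Env(E)$.
\end{enumerate}
In particular, every completely contractively complemented subspace of $L_p(M)$ is completely isometric to $e_1L_p(A)e_2$ for some von Neumann algebra $A$ and projections $e_1,e_2\in A$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:env}, we only need to prove that (1) implies (2). Let $P$ be a completely contractive projection onto $E$. Suppose first that $p<2$.

\begin{claim}
Let $z\in\ker P$, and let $x$ be a finite tuple in $E$, with $H$ and $v_i$ as in \eqref{eq:polar}. Let $\mc V$ be the weak* closure of $\sum_iv_i\mc B_x$. Then $\tau(w^*z)=0$ for all $w\in\mc V\cap\mc L^1$.
\end{claim}

\begin{proof}[Proof of Claim]
We use the notation of \eqref{eq:ay} and \eqref{eq:X}, with $c$ self-adjoint. Fix $i\le d$ and $e\in M_k$. The matrix $(\alpha_1|\cdots|\alpha_d)$ is invertible, so there is a scalar matrix $\beta$ with $\alpha_j^*\beta=\delta_{ij}D^{1/2}e$ for all $j$. Then $Z=\beta\otimes z$ satisfies
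\[
X_\vep^*Z=a^{1/2}(e\otimes v_i^*z).
\]
The contraction $\mathrm{id}\otimes P$ sends $X_\vep+tZ$ to $X_\vep$ for every $t\in\C$. So Lemma \ref{lem:orth}(2) applies to $X_\vep$ and $Z$. By \eqref{eq:res} we have $(1+a_\vep)^{-1}a^{1/2}=b(a)(1+\vep y\kappa(a))^{-1}$. Using Lemma \ref{lem:orth}(1) to move $b(a)$ inside the trace, we obtain
\[
\tau\Big((1+\vep y\kappa(a))^{-1}\,(e\otimes v_i^*z)\,b(a)\Big)=0
\]
for all small $\vep$. Here $(e\otimes v_i^*z)b(a)$ is integrable, so we may expand in powers of $\vep$:
\[
\tau\Big((y(c)\kappa(a))^n\,(e\otimes v_i^*z)\,b(a)\Big)=0\qquad(n\ge1).
\]
This identity is polynomial in $c$, so it holds for all $c$.

Now take $k=n+1$, with indices $0,\dots,n$. Let $D=\mathrm{diag}(1,t_1,\dots,t_n)$, $e=e_{n0}$ and $y(c)=\sum_{l=1}^ne_{l-1,l}\otimes y_l$, where each $y_l$ has the form $v_j^*v_{j'}$. We find that the integrable operator $v_i^*zb(H)$ annihilates every word
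\[
y_1\kappa(t_1H)\cdots y_n\kappa(t_nH).
\]
The span of these words is an algebra that contains $\kappa(H)$. Its weak* closure also contains each $v_j^*v_{j'}$, because $\kappa(tH)\to r$ strongly as $t\to\infty$. So this closure is $\mc B_x$. It follows that $\tau(w^*zb(H))=0$ for all $w\in\mc V$.

The space $\mc V$ is a right $\mc B_x$-module. For real $f\in C_c(0,\infty)$ we may therefore replace $w$ by $w\cdot(f/b)(H)$, which gives $\tau(w^*zf(H))=0$. Suppose now that $w\in\mc V\cap\mc L^1$. Since $p>1$, we have $z\in\mc L^1+\mc M$, and so $w^*z\in\mc L^1$. Letting $f$ increase to $1$ gives $\tau(w^*zr)=0$. As $w=wr$, the claim follows.
\end{proof}

We check that $x_if(x_i^*x_i)\in\mc V$ for $f\in C_c(0,\infty)$. Write $v_i=u|v_i|$. Then $u$ is the strong limit of $v_i(\delta+|v_i|)^{-1}$ as $\delta\to0$, so $u\in\mc V$. The operator $|v_i|H^{1/2}\in\mc L^0(\mc B_x)$ has modulus $|x_i|$, so it equals $u'|x_i|$ for some $u'\in\mc B_x$. Hence
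\[
x_if(x_i^*x_i)=u\cdot u'|x_i|f(x_i^*x_i)\in\mc V.
\]

Together with \eqref{eq:pair}, this shows that every monomial in the generators of $\mc A_E$ that lies in the $(1,2)$ corner has the form $e_{12}\otimes w$, with $w\in\mc V\cap\mc L^1$ for some finite tuple in $E$. Let $\mc A_0$ be the span of all monomials. The claim gives $\tau(W\tilde z)=0$ for all $W\in\mc A_0$ and all $z\in\ker P$.

Suppose in addition that $z\in\Env(E)$. For $W\in\mc A_0$, the element $W\tilde z$ belongs to $\mc L^1(\mc A_E)$ and annihilates the weak*-dense algebra $\mc A_0$. So $W\tilde z=0$ for all $W\in\mc A_0$, and therefore $z=0$. Finally, if $z_0\in\Env(E)$, then $z_0-Pz_0\in\Env(E)\cap\ker P=\{0\}$. Thus $\Env(E)=E$.

Now let $p>2$. The adjoint $P^*$ is a completely contractive projection on $L_{p'}(M)$. By the case just proved, its range $F$ satisfies $F=\Env(F)$. By uniqueness of norming functionals, $x\in E$ if and only if $J(x)\in F$. Since $J(u|x|)=u|x|^{p-1}$, the algebras $\mc A_E$ and $\mc A_F$ have the same generators. So if $z\in\Env(E)$, then $J(z)\in\Env(F)=F$, and hence $z\in E$.
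\end{proof}

The theorem gives a description of the envelope that does not mention the core.

\begin{corollary}
Let $1<p<\infty$, $p\ne2$, and $E\subseteq L_p(M)$. Then $\Env(E)$ is the smallest completely contractively complemented subspace that contains $E$. Every complete contraction of $L_p(M)$ that fixes $E$ pointwise also fixes $\Env(E)$ pointwise.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{thm:proj} and Proposition \ref{prop:env}. For the second, the mean ergodic theorem shows that the fixed points of a complete contraction form a completely contractively complemented subspace.
\end{proof}

\section{The Ramsey property for hyperfinite $L_p$-spaces}\label{sec:hyp}

For the rest of the paper, \emph{$1\le p<\infty$ is not an even integer}. Let $R$ be the injective factor of type $\mathrm{III}_1$ with separable predual. We use the following known results.

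\begin{enumerate}[(R1)]
\item The factor $R$ is unique up to isomorphism \cite{Con,Haa}. In particular $R\cong M_2(R)\cong R\vn R$, and $R$ is an infinite tensor product of matrix algebras with respect to a faithful product state. We write $R=R_n\vn R^n$, where $R_n$ is the product of the first $n$ factors. We let $\omega^n\in L_2(R^n)_+$ represent the product state of the remaining factors. The union of the spaces $L_2(R_n)\otimes\omega^n$ is dense in $L_2(R)$.
\item If $A$ is injective, with separable predual and center $Z$, then $A\vn R\cong Z\vn R$. Indeed, almost all the factors in the central decomposition of $A\vn R$ are injective of type $\mathrm{III}_1$, and a direct integral of copies of one factor is a tensor product \cite[Chapter IV]{Tak}.
\item The unitary orbit of any normal state of $R$ is norm dense among the normal states \cite{CS}. Equivalently, any two positive unit vectors of $L_2(R)$ are approximately unitarily conjugate.
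\item The unitary group $U(R)$ is weak* dense in the unit ball of $R$ \cite{Dye}.
\item The group $U(R)$ is extremely amenable in the strong topology \cite{GP}.
\end{enumerate}

Let $\mc H_p$ be the class of finite-dimensional operator spaces that embed completely isometrically into $L_p(R)$. It contains the finite-dimensional subspaces of $L_p(M)$ for every injective $M$ with separable predual. Indeed, $M$ embeds with expectation into $M\vn R\cong Z\vn R$. The latter embeds with expectation into the tensor product of $R$ with the hyperfinite $\mathrm{II}_1$ factor, and this product is isomorphic to $R$.

\subsection{Approximate ultrahomogeneity}

A \emph{bimodule embedding} of a von Neumann algebra $A$ into $N$ is a pair $(\pi,V)$, where $\pi:A\to N$ is a normal $*$-homomorphism, not necessarily unital, and $V:L_2(A)\to L_2(N)$ is an isometry such that $V(a\xi b)=\pi(a)V(\xi)\pi(b)$. Bimodule embeddings can be composed and tensored.

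For finite tuples in $L_2(N)$, write $\eta\succ\eta'$ if $\eta'$ is a limit of tuples $(a\eta_ib)_i$ with $a,b$ contractions of $N$. This is a closed relation.

\begin{lemma}\label{lem:unique}
Let $A$ be injective with separable predual, and let $(\pi,V)$ and $(\pi',V')$ be bimodule embeddings of $A$ into $R$. Then $V\xi\succ V'\xi$ for every finite tuple $\xi$ in $L_2(A)$.
\end{lemma}

\begin{proof}
Suppose first that $A$ is finite-dimensional, with matrix units $e^j_{kl}$. We also regard these as an orthonormal basis of $L_2(A)$. Put $\eta_j=V(e^j_{11})$ and $\eta_j'=V'(e^j_{11})$, and let $\delta>0$. By (R3) and polar decomposition, there are contractions $a_j,b_j$ with $\|a_j\eta_jb_j-\eta_j'\|_2<\delta$. The elements
\[
a=\sum_{j,k}\pi'(e^j_{k1})\,a_j\,\pi(e^j_{1k}),\qquad b=\sum_{j,k}\pi(e^j_{k1})\,b_j\,\pi'(e^j_{1k})
\]
are contractions. Moreover $aV(e^j_{kl})b=\pi'(e^j_{k1})a_j\eta_jb_j\pi'(e^j_{1l})$ is within $\delta$ of $V'(e^j_{kl})$. This settles the finite-dimensional case.

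Suppose next that $A=L_\infty(\mu)\vn R$ for a probability measure $\mu$. If $Z_0\subseteq L_\infty(\mu)$ is a finite-dimensional unital subalgebra, then $\zeta\mapsto\zeta\otimes\omega^n$ gives a bimodule embedding of $Z_0\otimes R_n$ into $A$. Every finite tuple in $L_2(A)$ is a limit of tuples lying in the range of one such embedding. So the conclusion follows from the first case.

In general, fix a positive unit vector $\omega\in L_2(R)$ and tensor both embeddings with the identity of $R$. By (R1), (R2) and the second case,
\[
V\xi\otimes\omega\succ V'\xi\otimes\omega\qquad\text{in }L_2(R\vn R).
\]
By (R1) and (R3), there are isomorphisms $\psi_n:R^n\vn R\to R^n$ whose action on $L_2$ satisfies $\|\psi_n(\omega^n\otimes\omega)-\omega^n\|_2<1/n$. Put $\Psi_n=\mathrm{id}_{R_n}\otimes\psi_n:R\vn R\to R$. Then $\Psi_n(\eta\otimes\omega)\to\eta$ for all $\eta$ in the dense subspace of (R1), and hence for all $\eta\in L_2(R)$. The relation $\succ$ is closed and is preserved by isomorphisms. Therefore $V\xi\succ V'\xi$.
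\end{proof}

\begin{theorem}\label{thm:auh}
Let $E\subseteq L_p(R)$ be finite-dimensional, let $T\in\Emb(E,L_p(R))$, and let $\vep>0$. Then there are $u,w\in U(R)$ such that the map $x\mapsto uxw$, restricted to $E$, is within $\vep$ of $T$. In particular, the operator space $L_p(R)$ is approximately ultrahomogeneous.
\end{theorem}

\begin{proof}
The algebra $A_E$ is the range of a normal conditional expectation on $M_2(R)$, so it is injective with separable predual. The inclusion and the map $\Pi$ of Theorem \ref{thm:ext} give two bimodule embeddings of $A_E$ into $M_2(R)\cong R$.

Let $(x_i)$ be a basis of unit vectors of $E$. Put $\xi_i=\mc S(x_i)$ and $\xi_i'=\mc S(Tx_i)$. These are unit vectors of $L_2(R)$. We have $\tilde\xi_i\in L_2(A_E)$ and $\Pi(\tilde\xi_i)=\tilde\xi_i'$, because $\Pi$ respects polar decomposition and functional calculus. Lemma \ref{lem:unique} gives $\tilde\xi\succ\tilde\xi'$. The $(1,2)$ entry of $a\tilde\xi_ib$ is $a_{11}\xi_ib_{22}$, so $\xi\succ\xi'$ in $L_2(R)$.

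Thus, for each $\delta>0$, there are contractions $a,b\in R$ with $\mathrm{Re}\langle a\xi_ib,\xi_i'\rangle>1-\delta$ for all $i$. By (R4), we can replace first $a$ and then $b$ by unitaries $u$ and $w$ while keeping these strict inequalities. Then $\|u\xi_iw-\xi_i'\|_2^2<2\delta$. Since $\mc S(ux_iw)=u\xi_iw$, the continuity of $\mc S^{-1}$ shows that $\|ux_iw-Tx_i\|_p$ can be made arbitrarily small for all $i$. As $E$ is finite-dimensional, this is the assertion.
\end{proof}

\subsection{The approximate Ramsey property and extreme amenability}

\begin{theorem}\label{thm:arp}
Let $1\le p<\infty$ not be an even integer.
\begin{enumerate}[(1)]
\item The group $G=\Aut(L_p(R))$ is extremely amenable.
\item The class $\mc H_p$ has the (ARP).
\item If $X$ and $Y$ are subspaces of $S_p^m=L_p(M_m)$, then the space $Z$ in the (ARP) can be taken to be $S_p^n$ for some $n$.
\end{enumerate}
\end{theorem}

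\begin{proof}
(1): The action $x\mapsto uxw^*$ of $U(R)\times U(R)$ is continuous on $L_2(R)$. By the Mazur map, it is continuous on $L_p(R)$ as well. The resulting homomorphism $U(R)\times U(R)\to G$ has dense range by Theorem \ref{thm:auh}. Extreme amenability passes to products and to dense continuous images, so (R5) applies.

(2): Fix $X,Y\subseteq L_p(R)$, $k$ and $0<\vep<1$. We may assume that there is some $\phi_0\in\Emb(X,Y)$. Suppose that each finite-dimensional $Z\subseteq L_p(R)$ has a $k$-coloring $c_Z$ of $\Emb(X,Z)$ for which no set $\gamma\circ\Emb(X,Y)$ is $\vep$-monochromatic.

Let $\mc F$ be the space of $1$-Lipschitz maps from $\Emb(X,L_p(R))$ to $[0,1]^k$, where the cube has the maximum metric. It is compact in the topology of pointwise convergence, and $G$ acts continuously on it. Define $F_Z\in\mc F$ by
\[
F_Z(\phi)=\big(\min\{1,\mathrm{dist}(\phi,c_Z^{-1}(j))\}\big)_{j<k},
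\]
and let $F$ be a cluster point of the net $(F_Z)$.

By (1), the orbit closure of $F$ contains a fixed point. By Theorem \ref{thm:auh}, this fixed point is a constant map. Convergence in $\mc F$ is uniform on compact sets. So there is $\alpha\in G$ such that $F$ has oscillation less than $\vep$ on $\alpha\circ\Emb(X,Y)$. The same is then true of $F_Z$ for some $Z\supseteq\alpha(Y)$. Let $j=c_Z(\alpha\circ\phi_0)$. The $j$-th coordinate of $F_Z$ vanishes at $\alpha\circ\phi_0$, so it is less than $\vep$ on all of $\alpha\circ\Emb(X,Y)$. This set is therefore $\vep$-monochromatic, which is a contradiction.

(3): Choose the tensor product in (R1) with $R_1=M_m$. The expectations that preserve the product state embed the Schatten classes $Z_n=L_p(R_n)$ as an increasing sequence in $L_p(R)$, with $X,Y\subseteq Z_1$. Repeat the proof of (2) with this sequence in place of the net. The condition on $\alpha$ is open, and $\bigcup_nU(R_n)$ is strongly dense in $U(R)$. So we may take $\alpha(x)=uxw$ with $u,w\in U(R_{n_0})$ for some $n_0$. Then $\alpha(Y)\subseteq Z_n$ for all $n\ge n_0$, which is all that the argument requires.
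\end{proof}

\section{Amalgamation and the failure of the Ramsey property}\label{sec:T}

Let $\mc K_p$ be the class of finite-dimensional operator spaces that embed completely isometrically into $L_p(M)$ for some von Neumann algebra $M$.

\subsection{Amalgamation}

\begin{proposition}
Let $X,Y_1,Y_2\in\mc K_p$ and $\phi_i\in\Emb(X,Y_i)$. Then there are $Z\in\mc K_p$ and $\psi_i\in\Emb(Y_i,Z)$ such that $\psi_1\circ\phi_1=\psi_2\circ\phi_2$.
\end{proposition}

\begin{proof}
Let $Y_i\subseteq L_p(M_i)$. After cutting by support projections, we may assume that $M_i$ is $\sigma$-finite. Put $N_i=M_2(M_i)\oplus\C$. Theorem \ref{thm:ext}, applied to $\phi_2\circ\phi_1^{-1}$, identifies $A_{\phi_1X}$ and $A_{\phi_2X}$ with a single algebra $A$. Under this identification $\widetilde{\phi_1x}$ and $\widetilde{\phi_2x}$ are the same element of $L_p(A)$, for every $x\in X$.

Embed $A\oplus\C$ unitally in $N_i$. The conditional expectation onto $A$, together with a faithful normal state on the complementary corner, gives a faithful normal conditional expectation $N_i\to A\oplus\C$. Let $N$ be the free product of $N_1$ and $N_2$ amalgamated over $A\oplus\C$ with respect to these expectations \cite{Ued}. It has faithful normal conditional expectations onto $N_1$ and $N_2$, and both induce the same expectation onto $A\oplus\C$. Hence the two inclusions $L_p(N_i)\subseteq L_p(N)$ agree on $L_p(A)$. Put $\psi_i(y)=\tilde y\in L_p(N)$ and $Z=\psi_1(Y_1)+\psi_2(Y_2)$.
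\end{proof}

\subsection{An obstruction from property (T)}

Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$, and let $\Sigma$ be a finite generating set that contains the identity $e$. The group $\Gamma$ is not amenable, and its von Neumann algebra $N$ is a $\mathrm{II}_1$ factor generated by unitaries $\lambda_g$. By property (T) \cite{BHV}, there is a constant $K$ such that, in every unitary representation $\rho$ of $\Gamma$, each vector $\eta$ lies within $K\max_{s\in\Sigma}\|\rho(s)\eta-\eta\|$ of the invariant vectors. Put
\[
X=\mathrm{span}\{\lambda_s:s\in\Sigma\}\subseteq L_p(N).
\]

By Example \ref{ex:trace} we have $\Env(X)=L_p(N)$. So every $\phi\in\Emb(X,L_p(M))$ has a unique completely isometric extension $\widehat\phi$ to $L_p(N)$. For $g\in\Gamma$, define $\phi^g\in\Emb(X,L_p(M))$ by $\phi^g(x)=\widehat\phi(\lambda_gx)$. For $f\in\ell_\infty(\Gamma)$, put $f^g(h)=f(hg)$.

\begin{lemma}\label{lem:means}
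For every $\delta>0$ there is $\vep>0$ with the following property. For every von Neumann algebra $M$, one can assign to each $\phi\in\Emb(X,L_p(M))$ a state $m_\phi$ on $\ell_\infty(\Gamma)$ so that:
\begin{enumerate}[(1)]
\item $m_{\phi^g}(f)=m_\phi(f^g)$ for all $g$ and $f$;
\item $|m_\phi(f)-m_\psi(f)|\le\delta$ whenever $\|\phi-\psi\|_\cb\le\vep$ and $0\le f\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=\Emb(X,L_p(M))$. For $\phi\in\Omega$, restrict the isomorphism $\Pi$ of Theorem \ref{thm:ext} to the two diagonal corners of $A_X=M_2(N)$. This gives normal $*$-homomorphisms $\sigma_\phi,\pi_\phi:N\to M$. We abbreviate $\pi_\phi(\lambda_g)$ to $\pi_\phi(g)$, and similarly for $\sigma_\phi$. The unit vector $\xi_\phi=\mc S(\phi(1))\in L_2(M)$ has right support $\pi_\phi(1)$, and
\begin{equation}\label{eq:bim}
\sigma_\phi(a)\xi_\phi=\xi_\phi\pi_\phi(a)\quad(a\in N),\qquad \mc S(\widehat\phi(\lambda_g))=\xi_\phi\pi_\phi(g)\quad(g\in\Gamma).
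\end{equation}
The second formula gives $\xi_{\phi^g}=\xi_\phi\pi_\phi(g)$ and $\pi_{\phi^g}=\pi_\phi$. The first shows that $\pi_\phi(N)$ centralizes the state $c\mapsto\langle\xi_\phi c,\xi_\phi\rangle$ of $M$.

\emph{Construction of the states.} Let $\pi=\bigoplus_\phi\pi_\phi$, and put
\[
Q=\pi(1)\big(B(\ell_2\Omega)\vn M\big)\pi(1),\qquad C=\pi(N)'\cap Q.
\]
The algebra $Q$ acts by right multiplication on the Hilbert space of rows $\mc H=\bigoplus_\phi L_2(M)\pi_\phi(1)$. Let $\zeta_\phi\in\mc H$ be the row whose only nonzero entry is $\xi_\phi$, in position $\phi$. The family $(\zeta_\phi)$ is separating for $Q$.

Let $c\in C$. Its diagonal entry $c_{\phi\phi}$ commutes with $\pi_\phi(N)$. So $a\mapsto\langle\zeta_\phi c\,\pi(a),\zeta_\phi\rangle$ is a normal tracial functional on the factor $N$. Therefore
\[
\langle\zeta_\phi c\,\pi(a),\zeta_\phi\rangle=\tau_N(a)\,\langle\zeta_\phi c,\zeta_\phi\rangle .
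\]
It follows that the closed span of $\zeta_\phi C\pi(N)$ is isomorphic to $\ell_2(\Gamma)\otimes\overline{\zeta_\phi C}$. Here $\pi(g)$ acts on the first factor by $\delta_h\mapsto\delta_{hg}$, and $C$ acts on the second factor.

Since the $\zeta_\phi$ are separating, the direct sum of these cyclic modules is a faithful normal module over the von Neumann algebra generated by $\pi(N)$ and $C$. Every normal module embeds into a multiple of a faithful one. Hence there are a Hilbert space $\mc H'$ with a right action of $C$, and an isometry
\[
V:\mc H\to\ell_2(\Gamma)\otimes\mc H'
\]
that intertwines the actions of $\Gamma$ and of $C$.

For a unit vector $\zeta\in\mc H$ put $m_\zeta(f)=\langle(f\otimes1)V\zeta,V\zeta\rangle$, and let $m_\phi=m_{\zeta_\phi}$. Clearly $m_{\zeta\pi(g)}(f)=m_\zeta(f^g)$. If $\zeta,\zeta'$ are unit vectors, $c\in C$ is a contraction and $0\le f\le1$, then
\begin{equation}\label{eq:close}
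|m_\zeta(f)-m_{\zeta'}(f)|\le2\|\zeta'c-\zeta\| .
\end{equation}
Indeed, the action of $c$ commutes with $f^{1/2}\otimes1$, so $m_\zeta(f)^{1/2}\le m_{\zeta'}(f)^{1/2}+\|\zeta'c-\zeta\|$. This bounds $m_\zeta(f)-m_{\zeta'}(f)$ from above, and the same argument for $1-f$ bounds it from below.

\emph{Proof of (1).} Let $\psi=\phi^g$. Since $\pi_\psi=\pi_\phi$, the contraction $c=e_{\phi\psi}\otimes\pi_\phi(1)$ belongs to $C$. We have $\zeta_\psi=\zeta_\phi\pi(g)c$. By \eqref{eq:close}, $m_\psi=m_{\zeta_\phi\pi(g)}$.

\emph{Proof of (2).} Let $\phi,\psi\in\Omega$, and put
\[
t=\max_{s\in\Sigma}\|\xi_\phi\pi_\phi(s)-\xi_\psi\pi_\psi(s)\|_2 .
\]
The formula $\rho(g)\eta=\sigma_\psi(g)\eta\,\pi_\phi(g)^*$ defines a unitary representation on $\sigma_\psi(1)L_2(M)\pi_\phi(1)$. Take $\eta=\xi_\psi\pi_\phi(1)$. Then $\|\eta-\xi_\phi\|_2\le t$ and $\|\eta-\xi_\psi\|_2\le2t$. By \eqref{eq:bim}, for $s\in\Sigma$ we get
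\[
\|\rho(s)\eta-\eta\|_2=\|\sigma_\psi(s)\eta-\eta\pi_\phi(s)\|_2\le4t .
\]
So the projection $\eta_0$ of $\eta$ onto the invariant vectors satisfies $\|\eta_0-\xi_\phi\|_2\le(4K+1)t$.

The vector $\eta_0$ lies in the closed convex hull of the vectors $\rho(g)\eta=\xi_\psi\pi_\psi(g)\pi_\phi(g)^*$. By weak* compactness, $\eta_0=\xi_\psi c_0$ for some contraction $c_0\in\pi_\psi(1)M\pi_\phi(1)$. Since $\eta_0$ is invariant and $\xi_\psi$ has right support $\pi_\psi(1)$, we have $\pi_\psi(g)c_0=c_0\pi_\phi(g)$ for all $g$. Thus $c=e_{\psi\phi}\otimes c_0$ belongs to $C$, and $\|\zeta_\psi c-\zeta_\phi\|\le(4K+1)t$. By \eqref{eq:close},
\[
|m_\phi(f)-m_\psi(f)|\le2(4K+1)t\qquad(0\le f\le1).
\]
Finally, by \eqref{eq:bim} and the uniform continuity of the Mazur map, $t$ tends to $0$ with $\|\phi-\psi\|_\cb$, uniformly in $M$.
\end{proof}

\begin{theorem}\label{thm:fail}
There are a finite-dimensional $Y$ with $X\subseteq Y\subseteq L_p(N)$, an integer $k$ and $\vep>0$ with the following property. For every von Neumann algebra $M$, there is a $k$-coloring of $\Emb(X,L_p(M))$ for which no set $\gamma\circ\Emb(X,Y)$, with $\gamma\in\Emb(Y,L_p(M))$, is $\vep$-monochromatic. In particular, $\mc K_p$ does not have the (ARP).
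\end{theorem}

\begin{proof}
No state of $\ell_\infty(\Gamma)$ is invariant under right translations. By compactness of the state space, there are $\delta>0$, elements $g_1,\dots,g_l\in\Gamma$ and functions $0\le f_1,\dots,f_l\le1$ such that every state $m$ satisfies
\begin{equation}\label{eq:nonam}
\max_j|m(f_j^{g_j})-m(f_j)|>3\delta .
\end{equation}
Let $\vep$ be given by Lemma \ref{lem:means}, and put $Y=X+\sum_j\lambda_{g_j}X$. Partition $[0,1]^l$ into $k$ sets of diameter at most $\delta$ in the maximum metric. Given $M$, color $\phi\in\Emb(X,L_p(M))$ by the set that contains $(m_\phi(f_j))_j$.

Let $\gamma\in\Emb(Y,L_p(M))$, and let $\phi$ be its restriction to $X$. Since $\Env(Y)=\Env(X)$, the uniqueness in Theorem \ref{thm:ext} shows that $\gamma$ is the restriction of $\widehat\phi$. Hence $\phi$ and all the $\phi^{g_j}$ belong to $\gamma\circ\Emb(X,Y)$. If this set were $\vep$-monochromatic, then Lemma \ref{lem:means} would give
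\[
|m_\phi(f_j^{g_j})-m_\phi(f_j)|=|m_{\phi^{g_j}}(f_j)-m_\phi(f_j)|\le3\delta
\]
for every $j$. This contradicts \eqref{eq:nonam}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} T.~And\^o, Contractive projections in $L_p$ spaces, \emph{Pacific J. Math.} 17 (1966), 391--405.

\bibitem{AF} J.~Arazy and Y.~Friedman, Contractive projections in $C_p$, \emph{Mem. Amer. Math. Soc.} 95 (1992), no.~459.

\bibitem{Arh} C.~Arhancet, Contractively decomposable projections on noncommutative $L^p$-spaces, \emph{J. Math. Anal. Appl.} 533 (2024).

\bibitem{AR} C.~Arhancet and Y.~Raynaud, 2-positive contractive projections on noncommutative $L^p$-spaces, preprint, 2019.

\bibitem{BLLM1} D.~Barto\v{s}ov\'a, J.~L\'opez-Abad, M.~Lupini and B.~Mbombo, The Ramsey property for Banach spaces and Choquet simplices, \emph{J. Eur. Math. Soc.} 24 (2022); arXiv:1708.01317.

\bibitem{BLLM2} D.~Barto\v{s}ov\'a, J.~L\'opez-Abad, M.~Lupini and B.~Mbombo, The Ramsey property for operator spaces and noncommutative Choquet simplices, arXiv:2006.04799.

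\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BK} L.~G. Brown and H.~Kosaki, Jensen's inequality in semi-finite von Neumann algebras, \emph{J. Operator Theory} 23 (1990), 3--19.

\bibitem{Con} A.~Connes, Classification of injective factors, \emph{Ann. of Math.} 104 (1976), 73--115.

\bibitem{CS} A.~Connes and E.~St{\o}rmer, Homogeneity of the state space of factors of type $\mathrm{III}_1$, \emph{J. Funct. Anal.} 28 (1978), 187--196.

\bibitem{Dou} R.~G. Douglas, Contractive projections on an $L_1$ space, \emph{Pacific J. Math.} 15 (1965), 443--462.

\bibitem{Dye} H.~A. Dye, The unitary structure in finite rings of operators, \emph{Duke Math. J.} 20 (1953), 55--69.

\bibitem{FK} T.~Fack and H.~Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, \emph{Pacific J. Math.} 123 (1986), 269--300.

\bibitem{FT} T.~Falcone and M.~Takesaki, The non-commutative flow of weights on a von Neumann algebra, \emph{J. Funct. Anal.} 182 (2001), 170--206.

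\bibitem{FL} V.~Ferenczi and J.~L\'opez-Abad, Envelopes in Banach spaces, \emph{Banach J. Math. Anal.} 18 (2024).

\bibitem{FLMT} V.~Ferenczi, J.~L\'opez-Abad, B.~Mbombo and S.~Todorcevic, Amalgamation and Ramsey properties of $L_p$ spaces, \emph{Adv. Math.} 369 (2020), 107190.

\bibitem{GP} T.~Giordano and V.~Pestov, Some extremely amenable groups related to operator algebras and ergodic theory, \emph{J. Inst. Math. Jussieu} 6 (2007), 279--315.

\bibitem{Haa} U.~Haagerup, Connes' bicentralizer problem and uniqueness of the injective factor of type $\mathrm{III}_1$, \emph{Acta Math.} 158 (1987), 95--148.

\bibitem{Har} C.~D. Hardin, Isometries on subspaces of $L^p$, \emph{Indiana Univ. Math. J.} 30 (1981), 449--465.

\bibitem{JRS} M.~Junge, Z.-J. Ruan and D.~Sherman, A classification for 2-isometries of noncommutative $L_p$-spaces, \emph{Israel J. Math.} 150 (2005), 285--314.

\bibitem{JX} M.~Junge and Q.~Xu, Noncommutative Burkholder/Rosenthal inequalities, \emph{Ann. Probab.} 31 (2003), 948--995.

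\bibitem{KPT} A.~S. Kechris, V.~Pestov and S.~Todorcevic, Fra\"{\i}ss\'e limits, Ramsey theory, and topological dynamics of automorphism groups, \emph{Geom. Funct. Anal.} 15 (2005), 106--189.

\bibitem{LRR} C.~Le Merdy, \'E.~Ricard and J.~Roydor, Completely 1-complemented subspaces of Schatten spaces, \emph{Trans. Amer. Math. Soc.} 361 (2009), 849--887.

\bibitem{Lus} W.~Lusky, Some consequences of W.~Rudin's paper ``$L_p$-isometries and equimeasurability'', \emph{Indiana Univ. Math. J.} 27 (1978), 859--866.

\bibitem{MT} J.~Melleray and T.~Tsankov, Extremely amenable groups via continuous logic, arXiv:1404.4590.

\bibitem{NO} P.~W. Ng and N.~Ozawa, A characterization of completely 1-complemented subspaces of noncommutative $L_1$-spaces, \emph{Pacific J. Math.} 205 (2002), 171--195.

\bibitem{Pis} G.~Pisier, Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps, \emph{Ast\'erisque} 247 (1998).

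\bibitem{PX} G.~Pisier and Q.~Xu, Non-commutative $L^p$-spaces, in \emph{Handbook of the Geometry of Banach Spaces}, Vol.~2, North-Holland, 2003, 1459--1517.

\bibitem{Plo} A.~I. Plotkin, Continuation of $L^p$-isometries, \emph{J. Soviet Math.} 2 (1974), 143--165.

\bibitem{Ric} \'E.~Ricard, H\"older estimates for the noncommutative Mazur maps, \emph{Arch. Math.} 104 (2015), 37--45.

\bibitem{Rud} W.~Rudin, $L^p$-isometries and equimeasurability, \emph{Indiana Univ. Math. J.} 25 (1976), 215--228.

\bibitem{dlS} M.~de la Salle, Complete isometries between subspaces of noncommutative $L_p$-spaces, \emph{J. Operator Theory} 64 (2010), 265--298.

\bibitem{Tak} M.~Takesaki, \emph{Theory of Operator Algebras I, II}, Springer, 2002, 2003.

\bibitem{Ter} M.~Terp, \emph{$L^p$ spaces associated with von Neumann algebras}, Notes, University of Copenhagen, 1981.

\bibitem{Ued} Y.~Ueda, Amalgamated free product over Cartan subalgebra, \emph{Pacific J. Math.} 191 (1999), 359--392.

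\bibitem{Yea} F.~J. Yeadon, Isometries of non-commutative $L^p$-spaces, \emph{Math. Proc. Cambridge Philos. Soc.} 90 (1981), 41--50.

\end{thebibliography}

\end{document}
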